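\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\dl}{dl}
\DeclareMathOperator{\supp}{supp}

\title[Fixed-point-free automorphisms and derived length]{The derived length of a finite group with a fixed-point-free automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture that the derived length of a finite group with a fixed-point-free automorphism of order $n$ is bounded in terms of $n$ alone. For nilpotent groups we obtain the bound $5n8^n$. This is the group analogue of Kreknin's 1963 theorem on Lie rings. It was previously known only for $n$ prime and for $n=4$.
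\end{abstract}

\maketitle

\section{Introduction}

How do the fixed points of automorphisms control the structure of a finite group? Work on this question, including the theorem of Shumyatsky and Silveira \cite{SS} on automorphisms with Engel fixed points, starts from two classical results. A finite group with a fixed-point-free automorphism of prime order $q$ is nilpotent (Thompson \cite{T}), and its class is bounded in terms of $q$ (Higman \cite{Hi}). For an automorphism of arbitrary order, the corresponding statement has remained a conjecture (see, for example, the introduction of \cite{KMS}).

\medskip
\noindent\textbf{Conjecture.} \emph{If a finite group $G$ has a fixed-point-free automorphism of order $n$, then its derived length $\dl(G)$ is bounded in terms of $n$.}

\subsection*{Previous results}
Such a group is soluble, by the classification of finite simple groups (Rowley \cite{R}). Dade \cite{D} bounded its Fitting height in terms of $n$. Jabara \cite{J} improved that bound to $7\Omega(n)^2$, where $\Omega(n)$ is the number of prime factors of $n$ counted with multiplicity. So the conjecture is a problem about finite $p$-groups.

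It was proved for $n$ prime by Higman \cite{Hi} and for $n=4$ by Kov\'acs \cite{Ko}. Kreknin \cite{Kr} proved the analogue for Lie rings for every $n$. His theorem transfers to groups when the Mal'cev or Lazard correspondence is available. Other bounds involve a second parameter: the rank of $G$ (Shalev \cite{Sh}), or, when $n$ is a power of $2$, the nilpotency class of the centralizer of the involutory power of the automorphism (Shumyatsky; see \cite{KMS}, which also extends this result). Khukhro \cite{Kh} records the conjecture as open for all composite $n\ne4$, and Burde and Moens \cite{BM} list it as open in November 2026.

\subsection*{New results}
We prove the conjecture. Put $\beta(n)=35\,\Omega(n)^2\,n\,8^n$.

\begin{mainthm}\label{A}
Let $G$ be a finite group with a fixed-point-free automorphism of order $n$. Then $\dl(G)\le\beta(n)$. If $G$ is nilpotent, then $\dl(G)\le 5n8^n$.
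\end{mainthm}

The proof of the nilpotent case uses only Kreknin's theorem and elementary facts.

\begin{maincor}\label{B}
Let $\f$ be an automorphism of finite order $n$ of a group $G$.
\begin{enumerate}
\item If $G$ is locally finite and $C_G(\f)=1$, then $G$ is soluble and $\dl(G)\le\beta(n)$.
\item If $G$ is locally nilpotent and $C_G(\f)=1$, then $G$ is soluble and $\dl(G)\le5n8^n+2^n$.
\item If $G$ is finite, $(|G|,n)=1$ and $|C_G(\f)|=m$, then $G$ has a characteristic soluble subgroup whose index and derived length are bounded in terms of $m$ and $n$.
\item If $G$ is finite, $(|G|,n)=1$ and every element of $C_G(\f)$ is left Engel in $G$, then $G^{(\beta(n))}$ is nilpotent.
\end{enumerate}
\end{maincor}

\subsection*{The method}
The known obstacle is that the associated Lie ring of a $p$-group can have smaller derived length than the group. We therefore transfer a different invariant: the nilpotency index of the action of a normal subgroup on a module. This is preserved on passing to the associated graded module.

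We bound the derived length of the group induced on a module $M$ by induction on the number of eigenvalues of the automorphism on $M$. Section \ref{lie} uses the induction hypothesis to study a group acting on a module together with a Lie ring. Section \ref{step} applies the result to a suitable normal subgroup $N$ and to an iterated commutator subgroup $[N,K,\dots,K]$. It gives two inequalities, in opposite directions, between the nilpotency indices of their actions on $M$. Together these bound both indices.

Arguments with sums of degrees in a cyclic grading go back to \cite{Hi,Kr}. The use of the number of eigenvalues as a parameter for Lie rings is due to Shalev \cite{Sh}.

\section{A statement about modules}

We write $X^{(j)}$ for the derived series of a group or Lie ring, with $X^{(0)}=X$, and $\gamma_j(X)$ for the lower central series. A fixed-point-free automorphism of a finite group is fixed-point-free on every invariant section. We use this without further mention.

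\medskip
\noindent\textbf{Kreknin's theorem} \cite{Kr}\textbf{.} \emph{A Lie ring with a fixed-point-free automorphism of order dividing $n$ is soluble of derived length at most $2^n$.}
\medskip

Until Section \ref{end}, fix $n\ge2$ and a prime $p\nmid n$. Let $R=\Z_p[\omega]$, where $\Z_p$ is the ring of $p$-adic integers and $\omega$ is a primitive $n$th root of unity. Tensor products are over $\Z_p$. Let $\langle\f\rangle$ be a cyclic group of order $n$.

An \emph{admissible group} is a finite $p$-group $G$ on which $\langle\f\rangle$ acts, not necessarily faithfully, with $C_G(\f)=1$. A \emph{$(G,\f)$-module} is a left $R[G\rtimes\langle\f\rangle]$-module of finite cardinality.

Since $n$ is invertible in $R$, every $R\langle\f\rangle$-module $M$ decomposes as
\[
M=\bigoplus_{i\in\Z/n\Z}M_i,\qquad M_i=\{v\in M:\f v=\omega^iv\},
\]
compatibly with submodules and quotients. The \emph{support} of $M$ is $\supp M=\{i:M_i\ne0\}$.

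\begin{mainthm}\label{C}
For $0\le s<n$ put $f_s=17n2^n(4^s-1)$. If $G$ is admissible and $M$ is a $(G,\f)$-module with $|\supp M|\le s$, then $G^{(f_s)}$ acts trivially on $M$.
\end{mainthm}

The next lemma returns from modules to groups. It is also used inside the induction.

\begin{lemma}\label{back}
Suppose that Theorem \ref{C} holds for a given $s$. Let $h$ be a divisor of $n$ with $h\le s+1$. If $\f^h$ acts trivially on an admissible group $X$, then $\dl(X)\le f_s+2$.
\end{lemma}

\begin{proof}
Let $K=X^{(f_s)}$. The section $A=\gamma_2(K)/\gamma_4(K)$ is abelian and embeds in the $(X,\f)$-module $R\otimes A$. We have $(R\otimes A)_0=R\otimes C_A(\f)=0$. So the support of this module lies in $\{i\ne0:hi=0\}$, which has $h-1\le s$ elements. Hence $K$ centralizes $A$, that is, $\gamma_3(K)=\gamma_4(K)$. Since $K$ is nilpotent, $\gamma_3(K)=1$.
\end{proof}

For a finite $p$-group $K$, let $\Delta(K)$ be the augmentation ideal of $RK$, spanned by the elements $g-1$ with $g\in K$. It acts nilpotently on every finite $RK$-module. We use the standard inclusions
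\begin{equation}\label{aug}
\Delta(\gamma_j(K))\subseteq\Delta(K)^j,\qquad \Delta(K^{(j)})\subseteq\Delta(K)^{2^j}.
\end{equation}

\subsection*{Set-up for the induction}
Theorem \ref{C} is trivial for $s=0$. In Sections \ref{lie} and \ref{step} we fix $s$ with $1\le s<n$, put $f=f_{s-1}$, and call a module \emph{small} if its support has fewer than $s$ elements. The induction hypothesis is:
\begin{quote}
(H)\quad For every admissible $G$, the group $G^{(f)}$ acts trivially on every small $(G,\f)$-module.
\end{quote}
Fix a set $S\subseteq\Z/n\Z$ of size $s$, and let
\[
P=\{\alpha\in\Z/n\Z:S+\alpha=S\}.
\]
Then $P$ is a subgroup and $S$ is a union of its cosets, so $|P|\le s$. Moreover,
\begin{equation}\label{period}
|S\cap(S+\alpha)|<s\quad\text{for }\alpha\notin P.
\end{equation}
We use the constants
\[
d=2^n,\qquad c=4^n,\qquad b=c^{4d},\qquad e=f+d+n,\qquad t=2e+2 .
\]

\section{Groups acting together with Lie rings}\label{lie}

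A \emph{system} is a pair $\Sigma=(G,L)$, where $G$ is admissible and $L$ is a finite nilpotent Lie $R$-algebra on which $G\rtimes\langle\f\rangle$ acts by automorphisms, with $L_0=0$. By Kreknin's theorem, $L^{(d)}=0$.

A \emph{$\Sigma$-module} is a $(G,\f)$-module $V$ that is also a module for the Lie algebra $L$, such that $L^uV=0$ for some $u$ and
\[
g(xv)=(gx)(gv)\qquad(g\in G\rtimes\langle\f\rangle,\ x\in L,\ v\in V).
\]
Here $XV$ denotes the $R$-span of all $xv$ with $x\in X$ and $v\in V$, and $X^uV=X(X^{u-1}V)$. Note that $L_iV_j\subseteq V_{i+j}$.

The adjoint action makes $L$ a $\Sigma$-module. We call its $\Sigma$-submodules \emph{invariant ideals}. If $A$ is an invariant ideal, then $AV$ is a $\Sigma$-submodule of $V$. Thus $A^uV=0$ if and only if $V$ has a series of $\Sigma$-submodules of length at most $u$ whose factors are annihilated by $A$.

We define a derived series for $\Sigma$. Put $L^{[0]}=L$ and
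\[
L^{[j+1]}=\Delta(G^{(j)})L^{[j]}+[L^{[j]},L^{[j]}].
\]
For a $\Sigma$-module $V$ put
\[
D_jV=\Delta(G^{(j)})V+L^{[j]}V .
\]
In particular, $L^{[j+1]}=D_jL^{[j]}$. The goal of this section is the following.

\begin{proposition}\label{key}
If $V$ is a $\Sigma$-module with $\supp V\subseteq S$, then $(L^{[t]})^bV=0$.
\end{proposition}

\begin{lemma}\label{derived}
Let $V$ be a $\Sigma$-module and let $j,u\ge0$.
\begin{enumerate}
\item[(a)] $L^{[j]}$ is an invariant ideal containing $\Delta(G^{(j)})L$, and $D_jV$ is a $\Sigma$-submodule of $V$.
\item[(b)] $D_{j+u}V\subseteq D_j^{2^u}V$.
\item[(c)] If $V$ is small, then $D_{f+d}V=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g\in G$, $x\in L$ and $v\in V$ we have
\begin{equation}\label{leib}
(g-1)(xv)=((g-1)x)(gv)+x((g-1)v).
\end{equation}

(a) The assertions about $L^{[j]}$ are clear for $j=0$. Assume them for $j$. Then $D_jV$ is invariant under $G$ and $\f$, and \eqref{leib} with $g\in G^{(j)}$ shows that it is invariant under $L$. In particular, $L^{[j+1]}=D_jL^{[j]}$ is an invariant ideal. Also
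\[
\Delta(G^{(j+1)})L\subseteq\Delta(G^{(j)})^2L\subseteq\Delta(G^{(j)})L^{[j]}\subseteq L^{[j+1]}.
\]

(b) Both $\Delta(G^{(j+1)})V$ and $[L^{[j]},L^{[j]}]V$ lie in $D_j^2V$. So does $(\Delta(G^{(j)})L^{[j]})V$, by \eqref{leib}. Hence $D_{j+1}V\subseteq D_j^2V$, and (b) follows by induction on $u$.

(c) By (H), $G^{(f)}$ acts trivially on $V$. By \eqref{leib}, $\Delta(G^{(f)})L$ annihilates $V$. So for $j\ge f$ the image of $L^{[j+1]}$ in $\operatorname{End}V$ is the derived algebra of the image of $L^{[j]}$. Since $L^{(d)}=0$, we get $L^{[f+d]}V=0$.
\end{proof}

By (a), if $A$ is an invariant ideal, then $D_jA$ is an invariant ideal contained in $A\cap L^{[j]}$. Also, $\Sigma^{(j)}=(G^{(j)},L^{[j]})$ is again a system. Its operators $D_0,D_1,\dots$ are the operators $D_j,D_{j+1},\dots$ of $\Sigma$.

For an invariant ideal $A$, let $A\langle i\rangle$ be the invariant ideal generated by the component $A_i$. For $I\subseteq\Z/n\Z$ put
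\[
A(I)=\bigcap_{i\in I}A\langle i\rangle,\qquad A(\varnothing)=A.
\]
Let $\mathcal I$ be the set of all $s$-element subsets of $(\Z/n\Z)\setminus\{0\}$.

\begin{lemma}\label{decomp}
For every invariant ideal $A$ we have $D_eA\subseteq\sum_{I\in\mathcal I}A(I)$.
\end{lemma}

\begin{proof}
The $i$th component of $A(I)$ lies in $A(I\cup\{i\})$. So the quotient of $A(I)$ by $\sum_{i\notin I}A(I\cup\{i\})$ has support in $I$. If $|I|<s$, Lemma \ref{derived}(c) gives
\[
D_{f+d}A(I)\subseteq\sum_{i\notin I}A(I\cup\{i\}).
\]
Starting from $I=\varnothing$ and using Lemma \ref{derived}(b), we obtain
\[
D_eA\subseteq D_{f+d}^{\,s}A\subseteq\sum_{|I|=s}A(I).
\]
If $0\in I$, then $A(I)=0$, because $L_0=0$.
\end{proof}

We first treat ideals that act by commuting operators.

\begin{lemma}\label{abelian}
Let $V$ be a $\Sigma$-module with $\supp V\subseteq S$, and let $A$ be an invariant ideal with $[A,A]V=0$. Then $(D_eA)^cV=0$.
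\end{lemma}

\begin{proof}
Fix $I\in\mathcal I$ and consider the $\Sigma$-submodule
\[
U=\Bigl(\prod_{i\in I}A\langle i\rangle\Bigr)V.
\]
The order of the factors is immaterial. We claim that $U=0$.

Suppose not. Then $U/LU\ne0$, and $\Delta(G)$ acts nilpotently on this quotient. Hence $U/D_0U\neq0$. Choose $j\in\supp(U/D_0U)$, so that $j\in S$.

Let $i\in I$. Write $U=A\langle i\rangle Y$, where $Y$ is the $\Sigma$-submodule obtained by omitting the factor $A\langle i\rangle$. The $R$-module $E=A_iY+D_0U$ is $\f$-invariant and lies between $D_0U$ and $U$, so it is a $\Sigma$-submodule. Therefore $\{a\in L:aY\subseteq E\}$ is an invariant ideal. It contains $A_i$, hence it contains $A\langle i\rangle$. Thus $E=U$. It follows that $\supp(U/D_0U)\subseteq S+i$, and so $j-i\in S$.

Now $S$ contains the $s+1$ distinct elements $j-i$ with $i\in I\cup\{0\}$. This contradiction proves the claim.

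In particular, $A(I)^sV=0$ for every $I\in\mathcal I$. The operators from $A$ commute and $s|\mathcal I|\le n2^n\le c$. So the pigeonhole principle gives $\bigl(\sum_{I\in\mathcal I}A(I)\bigr)^cV=0$. Apply Lemma \ref{decomp}.
\end{proof}

Next we treat ideals whose commutators act centrally.

\begin{lemma}\label{heis}
Let $V$ be a $\Sigma$-module with $\supp V\subseteq S$. Let $Q$ be an invariant ideal, put $Z=[Q,Q]$, and suppose that $(D_0Z)V=0$. Then $(D_{e+1}Q)^{c^2+1}V=0$.
\end{lemma}

\begin{proof}
The hypothesis says that the operators on $V$ coming from $Z$ commute with those coming from $G$ and $L$. So each $Z_\alpha V$ is a $\Sigma$-submodule, with support in $S\cap(S+\alpha)$. Put
\[
V^\circ=\sum_{\alpha\notin P}Z_\alpha V,\qquad \overline V=V/V^\circ.
\]
By \eqref{period} and Lemma \ref{derived}(c),
\begin{equation}\label{circ}
L^{[e]}V^\circ=0.
\end{equation}
By the definition of $\overline V$, and because $Z_0=0$,
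\begin{equation}\label{comm}
[Q_i,Q_j]\overline V=0\quad\text{unless } i+j\in P\setminus\{0\}.
\end{equation}
Fix $I\in\mathcal I$. Steps 1--4 show that $[Q(I),Q]^s\,\overline V=0$.

\smallskip
\emph{Step 1. There is a subset $I'\subseteq I\setminus P$ such that}
\begin{enumerate}
\item[(i)] \emph{its elements lie in distinct cosets of $P$;}
\item[(ii)] \emph{if $i,i'\in I'$ are distinct and $i+i'\in P$, then $i+i'=0$;}
\item[(iii)] $(|I'|+1)|P|>s$.
\end{enumerate}

The sets $C\cup(-C)$, where $C\ne P$ is a coset of $P$, partition the complement of $P$. Consider one of these sets that meets $I$.

If $C\ne-C$ and $I$ contains both $i$ and $-i$ for some $i\in C$, select one such pair. In this case $I$ has at most $2|P|$ elements in $C\cup(-C)$. Otherwise $I$ has at most $|P|$ elements in $C\cup(-C)$, and we select one of them.

The set $I'$ of all selected elements satisfies (i) and (ii). Since $0\notin I$, we have $s=|I|\le(|P|-1)+|P||I'|$, which is (iii).

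\smallskip
\emph{Step 2. If $x_i\in Q_i$ for $i\in I'$, then $\prod_{i\in I'}x_i$ annihilates $\overline V$.}

By (ii) and \eqref{comm}, the $x_i$ commute on $\overline V$. Suppose that their product does not annihilate some $v\in\overline V_j$. Then $v\ne0$, and $x_iv\ne0$ for every $i\in I'$. So $S$ contains $j$ and all $j+i$ with $i\in I'$. These elements lie in $|I'|+1$ distinct cosets of $P$. Since $S$ is a union of cosets, this contradicts (iii).

\smallskip
\emph{Step 3. The product $\prod_{i\in I'}[Q_i,Q]$ annihilates $\overline V$.}

Suppose that, for some nonempty $I''\subseteq I'$,
\begin{equation}\label{mixed}
\Bigl(\prod_{k\in I''}Q_k\Bigr)\Bigl(\prod_{k\in I'\setminus I''}[Q_k,Q]\Bigr)\overline V=0.
\end{equation}
Step 2 gives this for $I''=I'$. We show that any $i\in I''$ can be removed from $I''$.

Take $x_k\in Q_k$ for $k\in I''$, a product $z$ of operators from the second bracket, and a homogeneous element $y\in Q_j$. We need the identity
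\[
[x_i,y]\Bigl(\prod_{k\in I''\setminus\{i\}}x_k\Bigr)z=0\quad\text{on }\overline V.
\]
If $i+j\notin P$, it follows from \eqref{comm}. If $i+j\in P$, then (i) gives $k+j\notin P$ for all $k\in I''\setminus\{i\}$. So $y$ commutes on $\overline V$ with these $x_k$, and it also commutes with $z$. Taking the commutator of the zero operator $(\prod_{k\in I''}x_k)z$ with $y$ gives the identity.

Repeating this, we reach \eqref{mixed} with $I''=\varnothing$.

\smallskip
\emph{Step 4. We have $[Q(I),Q]^s\,\overline V=0$.}

For $a,q\in Q$, $g\in G$ and $x\in L$, we have modulo $D_0Z$
\[
[ga,q]\equiv[a,g^{-1}q],\qquad [[x,a],q]\equiv-[a,[x,q]].
\]
Hence $\{a\in Q:[a,Q]\subseteq[Q_i,Q]+D_0Z\}$ is an invariant ideal. It contains $Q_i$, so it contains $Q\langle i\rangle$. Thus $[Q(I),Q]\subseteq[Q_i,Q]+D_0Z$ for every $i\in I$. Since $|I'|\le s$, the assertion follows from Step 3.

\smallskip
To finish, put $A=D_eQ$. The operators from $Z$ commute, so Lemma \ref{decomp}, Step 4 and the pigeonhole principle give $[A,A]^c\,\overline V=0$. Apply Lemma \ref{abelian} to each factor of the series $[A,A]^u\overline V$, $0\le u\le c$. This gives $(D_eA)^{c^2}\overline V=0$. Finally, $D_{e+1}Q\subseteq D_eA\subseteq L^{[e]}$, so the lemma follows from \eqref{circ}.
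\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Put $B=L^{[2e+1]}$. We claim that for every $j\ge 0$ and every $\Sigma$-module $U$ with support in $S$,
\begin{equation}\label{descent}
B^{(j+2)}U=0\quad\Longrightarrow\quad (B^{(j+1)})^{c^4}U=0.
\end{equation}

Let $Q=B^{(j)}$ and $Z=[Q,Q]$, and assume that $[Z,Z]U=0$. By Lemma \ref{abelian}, $U$ has a series of length at most $c$ whose factors $Y$ satisfy $(D_eZ)Y=0$. Since $Q\subseteq L^{[e]}$, Lemma \ref{heis} applies to the system $\Sigma^{(e)}$, its invariant ideal $Q$ and its module $Y$. It gives $(D_{2e+1}Q)^{c^2+1}Y=0$. Now $Z\subseteq[B,Q]\subseteq D_{2e+1}Q$. Therefore $Z^{c(c^2+1)}U=0$, which proves \eqref{descent}.

We have $B^{(d)}=0$. Apply \eqref{descent} for $j=d-2,\dots,0$, each time to the factors of the series already constructed. We obtain a series of $V$ of length at most $c^{4(d-1)}$ whose factors are annihilated by $[B,B]$. By Lemma \ref{abelian}, $(D_eB)^c$ annihilates each factor. Since $L^{[t]}=D_{2e+1}B\subseteq D_eB$, the proposition follows.
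\end{proof}

\section{The induction step}\label{step}

Let $G$ be admissible. Define
\[
J=2b(b+1),\qquad r=24n2^n+3,\qquad K=G^{(t+f)},\qquad H=K^{(r)}.
\]
Since $b=2^{8n2^n}$, we have
\begin{equation}\label{r}
2^r=8b^3\ge 4b^2(b+1)=2bJ.
\end{equation}
Let $\psi=\f^{|P|}$. It acts on a component of degree $\alpha$ as $\omega^{\alpha|P|}$, which equals $1$ exactly when $\alpha\in P$.

Let $N$ be the normal closure of $[H,\psi]$ in $G$, and put
\[
N_0=N,\qquad N_{j+1}=[N_j,K].
\]
These are normal $\f$-invariant subgroups of $G$ contained in $H$. Since $\psi$ acts trivially on $H/N$ and $|P|\le s$, Lemma \ref{back} for $s-1$ gives
\begin{equation}\label{top}
H^{(f+2)}\le N.
\end{equation}
It remains to bound the nilpotency index of the action of $N$ on modules with support in $S$.

We use the following standard construction. Let $X$ be a normal $\f$-invariant subgroup of $G$, and let $M$ be a $(G,\f)$-module. Put
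\begin{equation}\label{graded}
\begin{gathered}
L=\bigoplus_{j\ge1}R\otimes\bigl(\gamma_j(X)/\gamma_{j+1}(X)\bigr),\qquad W=R\otimes (X/X')\subseteq L,\\
V=\bigoplus_{u\ge0}\Delta(X)^uM/\Delta(X)^{u+1}M.
\end{gathered}
\end{equation}
Commutation in $X$ makes $L$ a nilpotent Lie $R$-algebra. It acts on $V$: the class of $x\in\gamma_j(X)$ acts as $x-1$, mapping the $u$th summand to the $(u+j)$th. This is a well-defined Lie action by \eqref{aug} and the identities
\begin{align*}
xy-1&=(x-1)+(y-1)+(x-1)(y-1),\\
[x,y]-1&=x^{-1}y^{-1}\bigl((x-1)(y-1)-(y-1)(x-1)\bigr).
\end{align*}
The group $G\rtimes\langle\f\rangle$ acts on each summand of $L$ by conjugation, and on each summand of $V$ through its action on $M$. We have $L_0=0$, because $\f$ is fixed-point-free on each $\gamma_j(X)/\gamma_{j+1}(X)$. So $(G,L)$ is a system and $V$ is a module for it. Moreover, $\supp V=\supp M$, and $W^mV$ is the sum of the summands of $V$ with $u\ge m$.

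\begin{lemma}\label{first}
If $M$ is a $(G,\f)$-module with $\supp M\subseteq S$, then
\[
\Delta(N_{j+1})^bM\subseteq\Delta(N_j)^{b+1}M\quad\text{for all }j\ge0.
\]
\end{lemma}

\begin{proof}
Use \eqref{graded} with $X=N_j$. The image of $N_{j+1}=[X,K]$ in $W$ lies in $\Delta(K)W$. This is contained in $L^{[t]}$ by Lemma \ref{derived}(a). By Proposition \ref{key}, a product of any $b$ elements of this image annihilates $V$. Applying such products to the summand $M/\Delta(X)M$ gives the assertion.
\end{proof}

\begin{lemma}\label{second}
If $M$ is a $(G,\f)$-module with $\supp M\subseteq S$, then
\[
\Delta(N)^{b+1}M\subseteq\Delta(N_J)M.
\]
\end{lemma}

\begin{proof}
Passing to $M/\Delta(N_J)M$, we may assume that $N_J$ acts trivially on $M$. We must then prove that $\Delta(N)^{b+1}M=0$.

Use \eqref{graded} with $X=N$, and write $\Delta=\Delta(K)$. For an $RG$-submodule $Y$ of $V$, put
\[
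T(Y)=\Delta\cdot(WY).
\]
This is again an $RG$-submodule of $V$.

\smallskip
\emph{Step 1. We have $T^b(V)=0$.}

By coprime action, $[H,\psi]=[[H,\psi],\psi]\le[N,\psi]$. So the image of $[H,\psi]$ in $W$ lies in $(\psi-1)W\subseteq\sum_{\alpha\notin P}W_\alpha$. The definition of $N$ now gives
\begin{equation}\label{gen}
W=\sum_{g\in G}\ \sum_{\alpha\notin P}gW_\alpha .
\end{equation}

Let $U$ be a factor of the series $(L^{[t]})^uV$, $0\le u\le b$. This series ends in $0$ by Proposition \ref{key}. Since $\Delta(G^{(t)})L\subseteq L^{[t]}$, the actions of $G^{(t)}$ and $L$ on $U$ commute. Hence $W_\alpha U$ is a $(G^{(t)},\f)$-module, with support in $S\cap(S+\alpha)$.

For $\alpha\notin P$ this module is small, by \eqref{period}. Hypothesis (H), applied to the admissible group $G^{(t)}$, shows that $K$ acts trivially on $W_\alpha U$. As $K$ is normal in $G$, it also acts trivially on $g(W_\alpha U)=(gW_\alpha)U$ for every $g\in G$. By \eqref{gen}, $K$ acts trivially on $WU$. Thus $T$ maps each term of the series into the next, and $T^b(V)=0$.

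\smallskip
\emph{Step 2. We have $\Delta^{bJ}(W^bV)=0$.}

The module $\Delta^JW$ is spanned by the image of $N_J$, so it annihilates $V$. Let $Y$ be an $RG$-submodule of $V$ and let $u\ge0$. Repeated use of \eqref{leib} gives
\[
\Delta^{u+J-1}(WY)\subseteq\sum_{i+j=u+J-1}(\Delta^iW)(\Delta^jY)\subseteq W(\Delta^uY),
\]
because the terms with $i\ge J$ vanish. Therefore
\[
\Delta^{u+J}(WY)\subseteq T(\Delta^uY).
\]
Taking $Y=W^{m-1}V$ and $u=(m-1)J$, we get $\Delta^{mJ}(W^mV)\subseteq T^m(V)$ by induction on $m$. Now use Step 1.

\smallskip
\emph{Step 3. Conclusion.}

In terms of $M$, Step 2 says that
\[
\Delta^{bJ}\Delta(N)^uM\subseteq\Delta(N)^{u+1}M\quad\text{for all }u\ge b.
\]
On the other hand, $N\le K^{(r)}$, so $\Delta(N)\subseteq\Delta^{2bJ}$ by \eqref{aug} and \eqref{r}. Hence
\[
\Delta(N)^{b+1}M\subseteq\Delta^{2bJ}\Delta(N)^bM\subseteq\Delta(N)^{b+2}M.
\]
Since $\Delta(N)$ acts nilpotently on $M$, it follows that $\Delta(N)^{b+1}M=0$.
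\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $M$ be a $(G,\f)$-module with support in $S$. Let $a_j$ be the least non-negative integer with $\Delta(N_j)^{a_j}M=0$.

Lemmas \ref{first} and \ref{second} apply to every $(G,\f)$-submodule of $M$, so they can be iterated. For all $u\ge0$ we obtain
\[
\Delta(N_{j+1})^{bu}M\subseteq\Delta(N_j)^{(b+1)u}M,\qquad
\Delta(N)^{(b+1)u}M\subseteq\Delta(N_J)^uM.
\]
With $\theta=b/(b+1)$, these inclusions give
\[
a_{j+1}\le b\Bigl\lceil\frac{a_j}{b+1}\Bigr\rceil\le\theta(a_j+b),\qquad a_0\le(b+1)a_J.
\]
Since $\theta(b^2+b)=b^2$, the first inequality yields $a_j\le b^2+\theta^ja_0$ by induction on $j$. Bernoulli's inequality gives $\theta^{-J}\ge1+J/b>2(b+1)$. Consequently
\[
a_0\le(b+1)a_J\le b^2(b+1)+\tfrac12a_0 .
\]
So $a_0\le2b^2(b+1)\le2^r$. By \eqref{aug}, $N^{(r)}$ acts trivially on $M$.

Recall that $H=G^{(t+f+r)}$. By \eqref{top}, $G^{(k)}$ acts trivially on $M$ for
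\begin{align*}
k&=(t+f+r)+(f+2)+r\\
&=4f+48n2^n+2^{n+1}+2n+10\\
&\le4f+51n2^n=f_s,
\end{align*}
where the inequality uses $n\ge2$. As $S$ was an arbitrary set of size $s$, the induction is complete.
\end{proof}

\section{Proofs of the main results}\label{end}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\f$ be the automorphism. Suppose first that $G$ is nilpotent. It suffices to bound the derived length of each nontrivial Sylow $p$-subgroup $X$ of $G$.

Write $n=p^am$ with $p\nmid m$. The $p$-group $C_X(\f^{p^a})$ is acted on by the $p$-group $\langle\f\rangle/\langle\f^{p^a}\rangle$ without nontrivial fixed points, so it is trivial. Thus $m\ge2$, and $X$ is admissible for the cyclic group $\langle\f^{p^a}\rangle$ of order $m$. Apply Theorem \ref{C} and Lemma \ref{back} with $m$ in place of $n$, with $s=m-1$ and $h=m$. They give
\[
\dl(X)\le17m2^m(4^{m-1}-1)+2\le5m8^m\le5n8^n.
\]

In general, $G$ is soluble by \cite{R} and has Fitting height at most $7\Omega(n)^2$ by \cite{J}. Each factor of the Fitting series is nilpotent and has a fixed-point-free automorphism of order dividing $n$. Hence $\dl(G)\le7\Omega(n)^2\cdot5n8^n=\beta(n)$.
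\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Note that $\beta(k)\le\beta(n)$ whenever $k$ divides $n$.

(1) Every finite subset of $G$ lies in a finite $\f$-invariant subgroup, to which Theorem \ref{A} applies.

(2) In the same way, we may assume that $G$ is finitely generated, and hence nilpotent. Its torsion subgroup $X$ is finite, so $\dl(X)\le5n8^n$.

The map $x\mapsto x^{-1}\f(x)$ is injective on $X$, hence bijective. If $\f$ fixes a coset $gX$, then $g^{-1}\f(g)=x^{-1}\f(x)$ for some $x\in X$. Then $\f$ fixes $gx^{-1}$, so $g\in X$. Thus $\f$ is fixed-point-free on the torsion-free nilpotent group $G/X$.

Every element of the Mal'cev completion of $G/X$ has a positive power in $G/X$. So $\f$ is fixed-point-free on the completion, and hence on its rational Lie algebra. Kreknin's theorem and the Mal'cev correspondence give $\dl(G/X)\le2^n$.

(3) By Hartley's theorem \cite{Ha}, $G$ has a soluble subgroup of index bounded in terms of $m$ and $n$. So the soluble radical $X$ of $G$ also has bounded index.

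By coprime action, $|C_X(\f)|$ is the product of the numbers of fixed points on the factors of the derived series of $X$. So at most $\log_2m$ of these factors have nontrivial fixed points. By Theorem \ref{A}, a run of consecutive nontrivial factors without such fixed points has length at most $\beta(n)$. Hence $\dl(X)\le(1+\log_2m)(1+\beta(n))$.

(4) By Baer's theorem, the left Engel elements of a finite group lie in its Fitting subgroup $F(G)$. By coprime action, $\f$ is then fixed-point-free on $G/F(G)$. Apply Theorem \ref{A}.
\end{proof}

\end{document}
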